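# Unbiased testing of singular algebraic hypotheses in exponential families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a polynomial restriction on the parameter of an exponential family can be tested with rejection probability exactly $\alpha$ at every null point, singular points included, without giving up root-$n$ power. The answer depends on the distance $\delta$ from the alternative to the *complex* solutions of the null equations. For families with continuous sufficient statistics, a sample-splitting construction gives a randomized test that is exactly unbiased at every sample size and has type II error at most $C\exp(-cn\delta^2)$. When the natural parameter space is all of $\mathbb R^d$, no similar test does better, apart from the constants. A modified test keeps exact unbiasedness and the detection rate, and has the local power of the likelihood ratio test at every regular null point. For mediation effects, tetrads and the number of non-zero canonical correlations in normal samples with unknown covariance, $\delta$ is comparable to ordinary distance, so exact unbiasedness is available at the minimax rate.

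## 1 Introduction

Many statistical hypotheses are systems of polynomial equations. Absence of mediation says that a product of two regression coefficients vanishes, and a bound on the number of non-zero canonical correlations says that certain minors vanish. Such a null set $S$ typically has singular points, at which the linearization behind Wald and likelihood ratio tests breaks down. A test with power function $\beta$ is *similar* if
$$\beta(\theta)=\alpha\quad\text{for all }\theta\in S,$$
and, for the null sets considered here, *unbiased* if in addition $\beta\ge\alpha$ everywhere. We want to know which alternatives such a test can detect.

The failure of chi-squared calibration at singular points is well documented (Drton, 2009; Drton and Xiao, 2016; Dufour et al., 2025). Conservative critical values restore validity (Andrews and Mikusheva, 2016), but not similarity. The incomplete $U$-statistics of Sturma et al. (2024) are calibrated asymptotically at singular points. Their standard deviation remains of order $n^{-1/2}$ there, however, so near a zero of order $k$ they respond only to alternatives at distance $n^{-1/(2k)}$. For the product hypothesis with known variances, exactly similar tests with root-$n$ power have been built from the fact that the null set is a union of two lines (van Garderen and van Giersbergen, 2020; Miles and Chambaz, 2021).

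The general existence question is much older. Wijsman (1958) produced similar tests for polynomial restrictions by means of differential operators, and Linnik (1968) developed an analytic theory of such tests. McCormack (2025) gives an algebraic criterion for the existence of unbiased tests in multinomial models. In the other direction, Lehmann (1952) and Andrews (2012) showed that similarity on the boundary of an orthant destroys power against some fixed alternatives. To our knowledge, no general result says when similarity is harmless, or whether it is compatible with root-$n$ power at singular points and efficiency at regular ones.

We answer these questions for exponential families with continuous sufficient statistics. Let $\delta(\theta)$ be the distance from $\theta$ to the smallest complex algebraic set containing $S$. We construct exactly unbiased tests that are consistent whenever $\sqrt n\,\delta(\theta_n)\to\infty$, for any codimension and any type of singularity. This condition is also necessary when the natural parameter is unrestricted. Further, the tests can be chosen to lose nothing, to first order, at regular points.

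We share one ingredient with the treatment of canonical correlations by McKeague and Zhang (2020), who adapt the stabilized one-step estimator of Luedtke and van der Laan (2016, 2018). Under their null hypothesis, the gradient of the target depends on a direction that cannot be estimated. They let earlier observations make the selection, evaluate a one-step correction on later observations, and rescale it by a weight fixed by the earlier ones. The null calibration is then free of what was selected.

Like them, we let earlier observations make a selection, here of a polynomial that vanishes on $S$. Two further ingredients make the calibration exact. The statistic evaluated on later observations is built using Wijsman's operator, and a weight stabilizes its range. The rate comes from letting the earlier observations also choose how many later ones enter each statistic.

Section 2 constructs the test and states the matching bounds. Section 3 treats efficiency, Section 4 gives examples, and Section 5 discusses limitations. The remaining proofs are in the Appendix.

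## 2 Test procedure

### 2.1 Preliminaries

Let $T_1,\dots,T_n\in\mathbb R^d$ be independent with law
$$P_\theta(dt)=e^{\theta^Tt}\nu(dt)/L(\theta),\qquad \theta\in\Theta,$$
where $\Theta$ is the non-empty interior of the set on which $L(\theta)=\int e^{\theta^Tt}\nu(dt)$ is finite. Write $\mu(\theta)$ and $\Sigma(\theta)$ for the mean and covariance. We assume throughout:

**(A)** For some $m_0$, the sum $T_1+\dots+T_{m_0}$ has a Lebesgue density that is bounded uniformly over $\theta$ in each compact subset of $\Theta$.

This covers the $p$-variate normal family with unknown mean and covariance, with $m_0=p+2$.

Fix $\alpha\in(0,1)$. A test is a measurable function of the data with values in $[0,1]$. The letter $K$ denotes a compact subset of $\Theta$. Positive constants $c,C$ may depend on $K$, $\alpha$, the family and the null set, but not on $n$ or $\theta$. The standard normal density on $\mathbb R^r$ is $\gamma_r$.

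For a base point $a\in\Theta$ and a block of $m\ge 2m_0$ observations, put
$$U=\{m\Sigma(a)\}^{-1/2}\sum_{i=1}^m\{T_i-\mu(a)\},\qquad h=\{m\Sigma(a)\}^{1/2}(\theta-a).$$
If $q_{a,m}$ is the density of $U$ under $P_a$, then its density under $P_\theta$ is
$$q_{a,m}(u)e^{h^Tu-\Lambda},\qquad \Lambda=m\{\log L(\theta)-\log L(a)-\mu(a)^T(\theta-a)\}.\tag{1}$$
The density $q_{a,m}$ is continuous, and the local limit theorem gives
$$\sup_{a\in K}\sup_u|q_{a,m}(u)-\gamma_d(u)|\to0\quad\text{as }m\to\infty.\tag{2}$$
Indeed, the usual proof by Fourier inversion (Bhattacharya and Ranga Rao, 1976, Section 19) is uniform on $K$. By (A) and Plancherel's theorem, the $2m_0$-th power of the characteristic function has bounded $L^1$ norm. By continuity and the Riemann–Lebesgue lemma, applied to an $L^1$-compact family of densities, its modulus stays away from one outside each neighborhood of zero.

A *pilot* based on $\ell\ge1$ observations with mean $\bar T$ is defined as follows. Take $\mu^{-1}(\bar T)$ if $\bar T\in\mu(\Theta)$, and a fixed point of $\Theta$ otherwise. Round the result to a rational point $a\in\Theta$ within distance $1/\ell$. Since $\mu$ is a diffeomorphism onto an open set, Chernoff's bound gives
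$$P_\theta(\|a-\theta\|>s)\le Ce^{-c\ell s^2},\qquad \theta\in K,\ 0<s\le1.\tag{3}$$
The pilot takes countably many values, so every choice based on it is measurable.

### 2.2 Distance to the complex null set

Let $S\subset\Theta$ be non-empty. Its Zariski closure $V\subset\mathbb C^d$ is the set of common complex zeros of all polynomials vanishing on $S$. We assume $V\ne\mathbb C^d$, so that $S$ satisfies at least one non-trivial equation. Then $S$ has empty interior, and by continuity of power functions every unbiased level-$\alpha$ test is similar. Define
$$\delta(\theta)=\min_{z\in V}\|\theta-z\|\le\operatorname{dist}(\theta,S).$$

A given system of equations for $S$ may be very flat near a singular point. The following lemma supplies an equation adapted to each base point.

**Lemma 1.** *There are constants $A$ and $g$, depending only on $V$, with the following property. For each $a\in\mathbb R^d\setminus V$ there is a real polynomial $F_a$ of degree at most $g$ such that $F_a\ge0$ on $\mathbb R^d$, $F_a=0$ on $S$, $F_a(a)=1$, and*
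$$|F_a(z)|\le A\quad\text{for all }z\in\mathbb C^d\text{ with }\|z-a\|\le\delta(a).$$

For hypersurfaces this is the classical relation between the size of a polynomial and the distance to its complex zeros (Hörmander, 1983, Section 11.1). We reduce the general case to it by projections, a device also used by Ji et al. (1992).

### 2.3 Stabilized test

For a real polynomial $F$, write $F^{a,m}(h)=F(a+\{m\Sigma(a)\}^{-1/2}h)$. Let $G$ be a smooth, compactly supported function with $q_{a,m}>0$ on its support. Define the block statistic
$$D(U)=\frac{\{F^{a,m}(-\nabla)G\}(U)}{q_{a,m}(U)},\tag{4}$$
which is taken to be zero off that support. It is bounded. The next identity is Wijsman's (1958), written in local coordinates.

**Lemma 2.** *For every $\theta\in\Theta$,*
$$E_\theta D=F(\theta)\,e^{-\Lambda}\int e^{h^Tu}G(u)\,du.$$

*Proof.* Insert (1) and integrate by parts. Each operator $-\partial_j$ becomes multiplication by $h_j$, and $F^{a,m}(h)=F(\theta)$. ∎

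To see the connection with one-step estimation, consider the $N(\theta,I)$ family and formally take $G=\gamma_d$. Then
$$D=F(a)+\nabla F(a)^T(\bar T-a)+\text{higher-order Hermite terms}.$$
This is the one-step estimator of $F(\theta)$ with its remainder removed. A compactly supported $G\ge0$ makes the statistic bounded while preserving the sign of its mean.

Fix a smooth symmetric probability density $\chi$ supported in the unit ball. For $n\ge2$, the test $\varphi_n$ proceeds as follows.

1. Compute a pilot $a$ from the first $\lfloor n/2\rfloor$ observations. If $\delta(a)=0$, reject with probability $\alpha$. Otherwise select $F=F_a$ from Lemma 1.
2. Let $m$ be the least integer $m\ge2m_0$ such that $\|\{m\Sigma(a)\}^{-1/2}\|\le\delta(a)$ and $q_{a,m}\ge\gamma_d/2$ on the unit ball. Form $M=\lfloor\lceil n/2\rceil/m\rfloor$ disjoint blocks of length $m$ from the remaining observations.
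3. Compute $D_1,\dots,D_M$ from (4) with $G=\chi$, and the stabilizing weight $w=1/\sup_u|D(u)|$.
4. Toss independent coins with success probabilities $(1+wD_j)/2$. Apply to the number of successes the randomized upper-tail test of size exactly $\alpha$ for the $\operatorname{Binomial}(M,1/2)$ law. If $M=0$, reject with probability $\alpha$.

Converting bounded variables into coins is a known route to exact tests; see, for example, Gossner and Schlag (2013).

### 2.4 Finite-sample results

**Theorem 1 (Exact unbiasedness and power).** *For every $n\ge2$, the power $\beta_n$ of $\varphi_n$ equals $\alpha$ on $S$ and is at least $\alpha$ on $\Theta$. Moreover,*
$$1-\beta_n(\theta)\le C\exp\{-cn\delta(\theta)^2\},\qquad\theta\in K.$$

Recall that a set is semialgebraic if it is a finite union of sets defined by finitely many polynomial equations and inequalities.

**Theorem 2 (Necessity of the complex distance).** *Suppose that $\Theta=\mathbb R^d$ and $S$ is semialgebraic. For every similar test based on $n$ observations, and every $\theta\in K$ with $\delta(\theta)\le c$,*
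$$1-\beta(\theta)\ge(1-\alpha)^2e^{-Cn\delta(\theta)^2},\qquad |\beta(\theta)-\alpha|\le\tfrac12\{e^{Cn\delta(\theta)^2}-1\}^{1/2}.$$
*In the $N(\theta,I)$ family, both bounds hold for all $\theta$ with $C=1$.*

In the setting of Theorem 2, therefore, a bounded sequence $\theta_n$ can be detected with power tending to one by similar tests, or by unbiased tests, **if and only if $\sqrt n\,\delta(\theta_n)\to\infty$**.

The exponential family is needed only for exactness. The next result applies along arbitrary sequences of distributions, so it gives uniform asymptotic similarity.

**Corollary 1.** *Let $\emptyset\neq S\subset\mathbb R^d$ have Zariski closure $V\neq\mathbb C^d$. There is a test based on an estimator $\hat\theta_n$ and a covariance estimator $\hat\Gamma_n$ with the following property. Suppose that $\theta_n$ is bounded, $\sqrt n(\hat\theta_n-\theta_n)\Rightarrow N(0,\Gamma)$, and $\hat\Gamma_n\to\Gamma$ in probability. Then the rejection probability tends to $\alpha$ if $\theta_n\in S$ for all $n$, and to one if $\sqrt n\,\delta(\theta_n)\to\infty$.*

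## 3 Efficiency at regular points

### 3.1 Algorithm

The coins in Section 2.3 waste a constant fraction of the information. We now remove this loss where $S$ is smooth.

Call $b\in S$ *regular of codimension $r\ge1$* if there is a vector $f=(f_1,\dots,f_r)^T$ of real polynomials vanishing on $S$, whose Jacobian $\dot f(b)$ has rank $r$, and whose real zero set agrees with $S$ near $b$. The regular points form a locally closed set, which is therefore the union of increasing compact sets $J_k$. On each $J_k$ we choose $f$ from the finite list given by a finite cover.

Let $\rho^2$ be the upper $\alpha$-quantile of $\chi^2_r$. For each sufficiently large $k$, choose a smooth, compactly supported function $g_k$ on $[0,\infty)$, constant near zero, such that:

- $-(1-1/k)\alpha\le g_k\le0$ on $[0,\rho]$, and $0\le g_k\le(1-1/k)(1-\alpha)$ on $[\rho,\infty)$;
- $\int_{\mathbb R^r}g_k(\|v\|)\gamma_r(v)\,dv=0$;
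- $g_k(x)-\{1(x>\rho)-\alpha\}\to0$ as $k\to\infty$, uniformly over $x\le k^2$ with $|x-\rho|\ge1/k$.

To obtain $g_k$, smooth and truncate $1(x>\rho)-\alpha$, and multiply by $1-1/k$. Then shrink the positive or the negative part, by a factor tending to one, to make the integral vanish.

Writing $\gamma_r(y)$ for the value of the density at radius $y$, put
$$G_k(v)=\int_{\|v\|}^\infty x^{1-r}\int_x^\infty y^{r-1}g_k(y)\gamma_r(y)\,dy\,dx,\qquad v\in\mathbb R^r.$$
The first two properties make the inner integral non-negative. Hence $G_k\ge0$, and $G_k$ has compact support. It is smooth, being a power series in $\|v\|^2$ near zero, and the radial form of the Laplacian gives
$$\Delta G_k(v)=g_k(\|v\|)\gamma_r(v).\tag{5}$$

For $b\in J_k$, let $H=\dot f(b)\Sigma(b)^{-1/2}$, $\Pi=H^T(HH^T)^{-1}H$ and $\Pi^\perp=I-\Pi$. Identify the ranges of these projections isometrically with $\mathbb R^r$ and $\mathbb R^{d-r}$. Let $\zeta_k$ be smooth and compactly supported, with $0\le\zeta_k\le1$ and $\zeta_k=1$ on $[0,k^2]$. Define
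$$F(\theta)=m\,f(\theta)^T(HH^T)^{-1}f(\theta),\qquad G(u)=G_k(\Pi u)\,\gamma_{d-r}(\Pi^\perp u)\,\zeta_k(\|\Pi^\perp u\|).\tag{6}$$

The test $\varphi_n^\star$ uses a slowly increasing sequence $k=k(n)$, specified in Appendix A.4.

1. Compute a pilot $a$ from the first $\lfloor n/k\rfloor$ observations, and put $m=n-\lfloor n/k\rfloor$.
2. If $\operatorname{dist}(a,J_k)>k/\sqrt n$, apply $\varphi_m$ to the remaining observations.
3. Otherwise select a point $b\in J_k$ nearest to $a$. Compute $D$ from (4) and (6), with base point $b$ and all the remaining observations as one block. Reject with probability $\alpha+D$.

### 3.2 Asymptotic results

Let $\pi_r(\lambda)$ be the probability that a $\chi^2_r$ variable with noncentrality $\lambda$ exceeds $\rho^2$.

**Theorem 3 (Efficiency).** *The sequence $k(n)$ can be chosen so that $\varphi_n^\star$ is exactly unbiased for every $n\ge2$ and has the following properties.*

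*(a) Its power tends to one along every sequence $\theta_n\in K$ with $\sqrt n\,\delta(\theta_n)\to\infty$.*

*(b) If $\theta_0$ is regular of codimension $r$, its power at $\theta_0+t/\sqrt n$ tends to $\pi_r(\lambda)$. Here $\lambda$ is the minimum of $(t-v)^T\Sigma(\theta_0)(t-v)$ over vectors $v$ tangent to $S$ at $\theta_0$.*

The limit in (b) is the local power of the likelihood ratio test. For $r=1$ it is the two-sided power envelope.

## 4 Examples

### 4.1 Hypotheses for which unbiasedness costs only constants

**Proposition 1.** *Let $\psi$ be a diffeomorphism of $\Theta$ onto an open subset of $\mathbb R^d$, given by rational functions whose denominators do not vanish on $\Theta$. Let $S=\psi^{-1}(Y)$ be non-empty, where $Y$ is either*

*(a) the zero set of a non-constant harmonic polynomial, or*

*(b) the set on which a matrix formed from distinct coordinates has rank at most $j$, with $j$ less than both of its dimensions.*

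*Then $\delta(\theta)\ge c\operatorname{dist}(\theta,S)$ for $\theta\in K$.*

For these hypotheses Theorem 1 gives type II error at most $C\exp\{-cn\operatorname{dist}(\theta,S)^2\}$. Near $S$, a lower bound of the same form holds for every level-$\alpha$ test, similar or not (Appendix A.3). So the rate is minimax.

In the multivariate normal family, the mean and covariance form such a parametrization $\psi$. So do the coefficients and residual variances of successive regressions. This gives two applications with all other parameters unknown.

*Mediation.* Let $b_1$ be the coefficient of the exposure in the regression of the mediator. Let $b_2$ be the coefficient of the mediator in the regression of the outcome on both. The polynomial $b_1b_2-t$ is harmonic. Thus $b_1b_2=t$ has an exactly unbiased, rate-optimal test for every $t$, $\alpha$ and $n\ge2$. Inverting these tests gives a confidence set with coverage exactly $1-\alpha$ at every parameter value.

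*Canonical correlations.* Part (b) covers the hypothesis that two normal vectors have at most $j$ non-zero canonical correlations. The level remains exactly $\alpha$ when the true number is smaller than $j$. A vanishing tetrad is the case of two bivariate vectors and $j=1$.

### 4.2 Hypotheses for which it costs more

Consider the $N(\theta,I)$ family. If $S$ is the boundary of an orthant, then $V$ is the union of the coordinate hyperplanes and $\delta(\theta)=\min_j|\theta_j|$. Theorem 2 forces power $\alpha$ whenever a coordinate vanishes, which is the phenomenon found by Lehmann (1952) and Andrews (2012).

Intermediate rates also occur. Let $S$ be the cusp $\theta_2^2=\theta_1^3$, and let $\theta=(-s,0)$ with $s>0$ small. The real distance to $S$ is $s$. The point $(-s,is^{3/2})$ lies in $V$, while $|z_2|^2<|z_1|^3$ whenever $\|z-\theta\|\le s^{3/2}/2$. Hence $\delta(\theta)\asymp s^{3/2}$. Unbiased tests detect this alternative precisely when $s\gg n^{-1/3}$, although biased tests need only $s\gg n^{-1/2}$.

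## 5 Discussion

Singularities do not by themselves obstruct exact inference at the root-$n$ rate. The obstruction comes from complex solutions of the null equations that lie much closer to the alternative than any real solution.

These are existence and rate results. We have not optimized the constants, which can be very large, and we do not propose the tests for routine use. The tests are randomized, and the objections of Perlman and Wu (1999) to tests designed for unbiasedness apply to them. Dependence on the ordering of the data can be removed by conditioning on $\sum_iT_i$, which leaves the power unchanged.

Discrete families are not covered. Also, when $\Theta\ne\mathbb R^d$, analytic continuation of the power function need not reach all of $V$. In that case we have proved optimality of the rate only for hypotheses with $\delta\asymp\operatorname{dist}(\cdot,S)$, such as those of Section 4.1.

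## Appendix

### A.1 Proof of Lemma 1

We use standard facts about degrees (Heintz, 1983; Harris, 1992, Lecture 18). The closure of the image of an irreducible variety under a linear projection is irreducible, and its dimension and degree are no larger. A proper irreducible variety of degree at most $e$ lies in a hypersurface of degree at most $e$.

Translate and dilate so that $a=0$ and $\delta(a)=1$; degrees are unchanged. Let $W$ be an irreducible component of $V$, of degree $e$. We construct a complex polynomial $Q_W$ of degree at most $e$ that vanishes on $W$ and satisfies
$$Q_W(0)=1,\qquad |Q_W(z)|\le(1+4^{ed}\|z\|)^e.\tag{A.1}$$

Suppose in general that $W\subset\mathbb C^p$ is irreducible, has degree at most $e$, and lies at distance at least $s>0$ from the origin.

If $\dim W=p-1$, take its defining polynomial $Q$ with $Q(0)=1$. On each complex line through the origin, $Q$ is a product of at most $e$ factors $1-t/t_j$ with $|t_j|\ge s$. Therefore $|Q(z)|\le(1+\|z\|/s)^e$.

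If $\dim W\le p-2$, project its projective closure from the origin into $\mathbb P^{p-1}$. The image is a proper subvariety, so some non-zero homogeneous polynomial $R$ of degree at most $e$ vanishes on $W$. Normalize $R$ so that the maximum of $|R|$ on the unit sphere is one, attained at $u$. Since $|R|\le2^e$ on the ball of radius two, Cauchy's estimate shows that $R$ is $2^e$-Lipschitz on the unit ball.

Write a unit zero of $R$ as $xu+y$, with $x\in\mathbb C$ and $y\perp u$. Then
$$|x|^e\le|R(xu)|\le2^e\|y\|.$$
Either $\|y\|\ge1/2$ or $|x|\ge1/2$, and in both cases $\|y\|\ge4^{-e}$. Orthogonal projection onto $u^\perp$ thus maps $W$ to a set at distance at least $4^{-e}s$ from the origin. The same holds for the Zariski closure of this set, which equals its Euclidean closure because the set is constructible.

After at most $d-1$ projections we reach a hypersurface. Composing its defining polynomial with the projections gives (A.1). Finally, let $Q=\prod_WQ_W$ and $F_a(z)=Q(z)\overline{Q(\bar z)}$. This polynomial has all the stated properties. ∎

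### A.2 Proof of Theorem 1

Condition on the pilot. By Lemma 2, the coins are independent with common success probability
$$p=\frac12+\frac w2F_a(\theta)e^{-\Lambda}\int e^{h^Tu}\chi(u)\,du.\tag{A.2}$$
This equals $1/2$ on $S$ and is at least $1/2$ everywhere. The binomial test has size $\alpha$ and power non-decreasing in $p$, which proves the first assertion.

By step 2 and Lemma 1, $|F_a^{a,m}|\le A$ on the complex unit ball. The coefficients of this polynomial are therefore bounded by a constant depending only on $V$. Since $q_{a,m}\ge\gamma_d/2$ on the support of $\chi$, we obtain $w\ge c$.

Now let $\theta\in K$ with $\delta=\delta(\theta)>0$, and note that $\delta$ is bounded on $K$. Choose $\kappa\le1/\{4(A+1)\}$ so small that the balls of radius $\kappa\delta(\theta)\le 1$ about points $\theta\in K$ lie in a fixed compact subset of $\Theta$. By (3), the event $\|a-\theta\|\le\kappa\delta$ fails with probability at most $Ce^{-cn\delta^2}$.

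On this event, $\delta/2\le\delta(a)\le2\delta$. By (2) and step 2, $m\le C/\delta^2$. Consequently
$$M\ge cn\delta^2-1,\qquad \Lambda\le Cm\|\theta-a\|^2\le C.$$
The Schwarz lemma gives
$$|F_a(\theta)-1|\le(A+1)\|\theta-a\|/\delta(a)\le1/2.$$
The integral in (A.2) is at least one, by Jensen's inequality and the symmetry of $\chi$. Hence $p\ge1/2+\eta$ for a constant $\eta>0$.

Suppose $M\ge1$, and put $t=\{M\log(1/\alpha)/2\}^{1/2}$. By Hoeffding's inequality under the null, the test rejects with certainty if there are at least $M/2+t$ successes. Applying the inequality again under $\theta$, the conditional type II error is at most
$$\exp\{-2(\eta M-t)_+^2/M\}\le\alpha^{-1}e^{-\eta^2M}.$$
The final bound is trivially true for $M=0$. Adding the failure probability of the pilot completes the proof. ∎

### A.3 Proof of Theorem 2

We first show that an entire function $B$ vanishing on $S$ vanishes on $V$. Let $W$ be an irreducible component of $V$, of dimension $j$. Remove from $S\cap W$ the singular locus of $W$ and the other components of $V$. The remaining set is semialgebraic, and it is Zariski dense in $W$ by the minimality of $V$.

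A semialgebraic set has the same dimension as its Zariski closure, and contains a real-analytic submanifold of that dimension (Bochnak et al., 1998, Sections 2.8–2.9). We thus obtain a $j$-dimensional submanifold of $\mathbb R^d$, contained in $S$ and in the smooth locus of $W$. It is totally real and of maximal dimension in that locus, so $B$ vanishes on a non-empty open subset of the locus. The smooth locus of an irreducible complex variety is connected and dense. Hence $B=0$ on $W$.

For a similar test $\varphi$, apply this to the entire function
$$B(z)=\int(\varphi-\alpha)\exp\Big(z^T\sum_it_i\Big)\,d\nu^{\otimes n}.$$
Choose $z\in V$ with $\|z-\theta\|=\delta(\theta)$. If $\theta\in K$ and $\delta(\theta)$ is small, then $L(z)\ne0$, and we may define
$$R_z=\exp\Big\{(z-\theta)^T\sum_iT_i\Big\}\{L(\theta)/L(z)\}^n.$$
We have $E_\theta R_z=1$, and $B(z)=0$ gives $E_\theta(\varphi R_z)=\alpha$. Moreover,
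$$\frac1n\log E_\theta|R_z|^2=\log\frac{L(\theta)L(2\operatorname{Re}z-\theta)}{|L(z)|^2}.$$
As a function of $z$ near $\theta$, the right side is smooth, non-negative and zero at $z=\theta$. It is therefore at most $C\|z-\theta\|^2$, uniformly on $K$. In the $N(\theta,I)$ family it equals $\|z-\theta\|^2$ for all $z$. Both assertions follow by applying the Cauchy–Schwarz inequality to
$$1-\alpha=E_\theta\{(1-\varphi)R_z\},\qquad \beta(\theta)-\alpha=E_\theta\{(\varphi-\tfrac12)(1-R_z)\}.\qquad∎$$

For an arbitrary level-$\alpha$ test and arbitrary $\Theta$, a real point $z\in S$ near $\theta$ satisfies $E_\theta\{(1-\varphi)R_z\}\ge1-\alpha$. The same calculation gives the lower bound used in Section 4.1.

### A.4 Proof of Theorem 3

First fix $k$ and let $n\to\infty$. The following limits are uniform over $b\in J_k$ and $\|\theta-b\|\le2k/\sqrt n$. For these parameters, $h=\{m\Sigma(b)\}^{1/2}(\theta-b)$ stays bounded.

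Because $f(b)=0$, the coefficients of $F^{b,m}(h)-\|\Pi h\|^2$ are $O(m^{-1/2})$. The functions $G$ in (6) are supported in a fixed ball and have uniformly bounded derivatives of each order. By (2), $q_{b,m}$ is eventually positive on that ball, and (5) yields
$$\sup_u\big|D(u)-g_k(\|\Pi u\|)\zeta_k(\|\Pi^\perp u\|)\big|\to0.$$
The margins in the bounds on $g_k$ now ensure that $0\le\alpha+D\le1$ for all large $n$.

Since $\Lambda-\|h\|^2/2\to0$, equations (1) and (2) give
$$\alpha+E_\theta D-\Psi_k(h)\to0,\tag{A.3}$$
where, for a standard normal vector $Z$,
$$\Psi_k(h)=\alpha+E\big[g_k(\|\Pi(h+Z)\|)\,\zeta_k(\|\Pi^\perp(h+Z)\|)\big].$$
Put $\varrho(\theta)=\inf_{s\in S}\|\Sigma(\theta)^{1/2}(\theta-s)\|$. By the implicit function theorem, $\{m\Sigma(b)\}^{1/2}(S-b)$ approaches the kernel of $\Pi$ on bounded sets. Therefore
$$\|\Pi h\|-\sqrt m\,\varrho(\theta)\to0.\tag{A.4}$$

Choose increasing integers $n_k\ge k^4$ such that, for $n\ge n_k$, step 3 is a well-defined test and the errors in (A.3) and (A.4) are at most $1/k$. Let $k(n)$ be the largest $k$ with $n_k\le n$. For the finitely many $n$ for which there is no such $k$, put $\varphi_n^\star=\varphi_n$.

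Conditionally on the pilot, step 2 is unbiased by Theorem 1. Step 3 is unbiased by Lemma 2, because $G\ge0$, $F\ge0$ and $F=0$ on $S$. Thus $\varphi_n^\star$ is exactly unbiased.

Now let $\theta_n\in K$ and $k=k(n)\to\infty$. By (3), the event $\|a-\theta_n\|\le k/(2\sqrt n)$ has probability tending to one. If step 3 is used on this event, then $\|\theta_n-b\|\le2k/\sqrt n\le 2/k$, and hence $\|h\|\le Ck$.

Uniformly over such $h$, with probability tending to one we have $\|h+Z\|\le k^2$ and $|\|\Pi(h+Z)\|-\rho|\ge1/k$. The third property of $g_k$ therefore gives $\Psi_k(h)=\pi_r(\|\Pi h\|^2)+o(1)$. The map $x\mapsto\pi_r(x^2)$ is uniformly continuous, so the conditional power in step 3 is
$$\pi_r\{m\varrho(\theta_n)^2\}+o(1).\tag{A.5}$$

For (a), we have $\varrho\ge c\delta$ on $K$ and $m/n\to1$, so (A.5) tends to one. The conditional power in step 2 tends to one by Theorem 1.

For (b), $\theta_0\in J_k$ for all large $n$. On the same event, $\|a-\theta_0\|\le k/\sqrt n$ for all large $n$, so step 3 is used. The selected point $b$ tends to $\theta_0$ and eventually has the same codimension. Finally $m\varrho(\theta_n)^2\to\lambda$, and (A.5) gives the result. ∎

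### A.5 Proof of Corollary 1

Draw an integer $j\ge1$ with probability $p_j(\hat\Gamma_n)$ proportional to $2^{-j}(j-\|\hat\Gamma_n\|)_+$. With an independent standard normal vector $Z$, set
$$W=\hat\theta_n+n^{-1/2}(jI-\hat\Gamma_n)^{1/2}Z.$$
The functions $p_j$ are continuous. By weak convergence and Fatou's lemma, the joint density of $j$ and $\sqrt n(W-\theta_n)$ has lower limit at least $p_j(\Gamma)$ times the $N(0,jI)$ density. This limit has total mass one, so Scheffé's argument gives convergence in total variation.

Take the test of Theorem 1 for the $N(\cdot,I)$ family and the null set $S/\sqrt j$. Write it, by sufficiency, as a function of the sample mean, and evaluate it at $W/\sqrt j$. If $\beta_{n,j}$ denotes its exact power function, the rejection probability is
$$\sum_jp_j(\Gamma)\,\beta_{n,j}(\theta_n/\sqrt j)+o(1).$$
Theorem 1 and dominated convergence finish the proof. ∎

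### A.6 Proof of Proposition 1

Let $Y_{\mathbb C}$ be the complex solution set of the equations defining $Y$. We claim that
$$\operatorname{dist}(x,Y)\le C\operatorname{dist}(x,Y_{\mathbb C}),\qquad x\in\mathbb R^d.$$
In case (b) the two distances are equal, by the Eckart–Young theorem over $\mathbb R$ and over $\mathbb C$.

In case (a), let $f$ be the harmonic polynomial and let $s=\operatorname{dist}(x,Y)>0$. Then $f$ has constant sign on the open real ball of radius $s$ about $x$. By the mean value property, the average of $|f|$ over this ball is $|f(x)|$. Equivalence of norms on polynomials of bounded degree gives
$$|f(x+sz)-f(x)|\le C\|z\|\,|f(x)|\quad\text{for complex }\|z\|\le1.$$
So there is no complex zero within distance $cs$ of $x$, which proves the claim.

Clearing denominators in the equations for $\psi(\theta)\in Y$ gives polynomials that vanish on $S$, and hence on $V$. On a small complex neighborhood of $K$, the denominators are non-zero and $\psi$ is Lipschitz. There $\psi$ maps $V$ into $Y_{\mathbb C}$. If $\delta(\theta)$ is small, the claim therefore gives $\operatorname{dist}(\psi(\theta),Y)\le C\delta(\theta)$. Since $\psi^{-1}$ is Lipschitz near $\psi(K)$, it follows that $\operatorname{dist}(\theta,S)\le C\delta(\theta)$. If $\delta(\theta)$ is not small, the same inequality holds because $\operatorname{dist}(\cdot,S)$ is bounded on $K$. ∎
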